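\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Critical points of the BMV coefficients]
{The Critical Points of the \\ Bessis-Moussa-Villani Trace Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hillar showed that positive semidefinite matrices $A$ and $B$ of norm $1$ at which a coefficient of $\Tr[(A+tB)^m]$ is extremal satisfy two Euler-Lagrange equations. He conjectured that all solutions of these equations commute. We prove this conjecture and list the solutions. Its Hermitian version holds for the coefficient of $t^k$ exactly when $k$ and $m-k$ are odd. In fact, stationarity under unitary conjugation of one matrix already forces commutativity. We also show that (1) for fixed spectra, every local extremum of a coefficient is global, (2) a noncommuting positive pair has one direction of conjugation in which all mixed coefficients of all powers increase, and (3) the commutation theorem holds for positive operators in every tracial von Neumann algebra.
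\end{abstract}
\maketitle

\section{Introduction}

The conjecture of Bessis, Moussa, and Villani \cite{BMV}, in the form found by Lieb and Seiringer \cite{LS}, says that $\Tr[(A+tB)^m]$ has no negative coefficient when $A$ and $B$ are positive semidefinite $n\times n$ matrices. The coefficient of $t^k$ is the trace of the \emph{Hurwitz product} $S_{m,k}(A,B)$, defined by
\[ (A+tB)^m=\sum_k S_{m,k}(A,B)\,t^k. \]

Hillar \cite{Hillar} approached the problem variationally. Let $m>k>0$, and give matrices the norm $\|A\|=\Tr[AA^*]^{1/2}$. His main theorem states that a pair at which $\Tr[S_{m,k}(A,B)]$ is smallest or largest, among positive semidefinite (resp.\ Hermitian) matrices of norm $1$, solves the \emph{Euler-Lagrange equations}
\begin{equation}\label{EL}
\begin{cases}
AS_{m-1,k}(A,B)&=\ A^2\Tr[AS_{m-1,k}(A,B)]\\
BS_{m-1,k-1}(A,B)&=\ B^2\Tr[BS_{m-1,k-1}(A,B)].
\end{cases}
\end{equation}
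He proposed to deduce the BMV conjecture from the following statement.

\begin{conj}[Hillar]\label{hillarconj}
If $A$ and $B$ are positive semidefinite (resp.\ Hermitian), have norm $1$, and solve \eqref{EL}, then $AB=BA$.
\end{conj}

Klep and Schweighofer \cite{KS} later shortened the variational argument, and Fleischhack and Friedland \cite{FF} extended the equations to Schatten norms. The BMV conjecture itself was proved in another way by Stahl \cite{Stahl} (see also \cite{Er}), and again by Hein\"avaara \cite{He}. Recently, Dinh, Le, and Vuong \cite{DLV} showed that pinching does not increase the coefficients, and P\u{a}unescu, R\u{a}dulescu, and Thom \cite{PRT} proved their nonnegativity in finite von Neumann algebras. Such inequalities bear on global extrema, but they do not exclude other solutions of \eqref{EL}. Damase and Khare \cite{DK} derive commutativity from a hypothesis of a different kind, the positivity of infinitely many Hurwitz products. To our knowledge, Conjecture \ref{hillarconj} has remained open.

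Call a Hermitian pair $(A,B)$ \emph{$(m,k)$-admissible} if $A$ is positive semidefinite in case $m-k$ is even, and $B$ is positive semidefinite in case $k$ is even. Positive semidefinite pairs are always admissible. Our main result needs no normalization, and it uses only the skew-Hermitian part of the first equation in \eqref{EL}.

\begin{thm}\label{main}
Let $m>k>0$, and let $(A,B)$ be $(m,k)$-admissible. If $A$ commutes with $S_{m-1,k}(A,B)$, then $AB=BA$.
\end{thm}

The hypothesis says that $U=I$ is a critical point of $\Tr[S_{m,k}(UAU^*,B)]$ on the unitary group. Thus admissible local extremizers commute under any constraint that depends only on the two spectra. For Hillar's constraint, we obtain a complete answer.

\begin{thm}\label{classify}
Let $m>k>0$. Conjecture \ref{hillarconj} is true for positive semidefinite matrices. For Hermitian matrices, it is true if and only if $k$ and $m-k$ are both odd. Moreover, an $(m,k)$-admissible pair of matrices of norm $1$ solves \eqref{EL} if and only if either
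\begin{enumerate}
\item $AB=0$, or
\item $B=\pm A$ and, when $m>2$, the matrix $A^2$ is a multiple of an orthogonal projection.
\end{enumerate}
\end{thm}

\begin{rem}
We do not use Stahl's theorem. Together with Hillar's theorem, Theorem \ref{classify} therefore proves the BMV conjecture by the route proposed in \cite{Hillar}.
\end{rem}

Next we describe the local extrema when the spectra are fixed.

\begin{thm}\label{local}
Let $m>k>0$, and let $(A,B)$ be $(m,k)$-admissible. Among Hermitian pairs with the same two spectra, $(A,B)$ is a local minimizer (resp.\ maximizer) of $\Tr[S_{m,k}]$ if and only if, in some orthonormal basis, $A=\operatorname{diag}(a_i)$ and $B=\operatorname{diag}(b_i)$ with
\[ (a_i-a_j)(b_i-b_j)\le0\quad(\text{resp. }\ge0)\quad\text{for all }i,j. \]
Every such local extremum is global.
\end{thm}

In particular, if $\alpha_i$ and $\beta_i$ are the eigenvalues of $A$ and $B$ in decreasing order, then
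\[ \sum_i\alpha_i^{m-k}\beta_{n+1-i}^k\le\binom mk^{-1}\Tr[S_{m,k}(A,B)]\le\sum_i\alpha_i^{m-k}\beta_i^k. \]
For positive semidefinite matrices, the right inequality also follows from Horn's singular value inequalities, and the left one is implied by the lower bound proposed by H\"agele (see \cite{Ha}).

We shall deduce Theorem \ref{main} from a stronger fact, in which a single direction serves all the coefficients.

\begin{thm}\label{ascent}
Let $A$ and $B$ be Hermitian with $AB\ne BA$. There is a skew-Hermitian matrix $K$ such that
\[ \frac{d}{d\varepsilon}\Tr[S_{m,k}(e^{\varepsilon K}Ae^{-\varepsilon K},B)]\Big|_{\varepsilon=0}>0 \]
for all $m>k>0$ for which $(A,B)$ is $(m,k)$-admissible.
\end{thm}

Finally, for positive pairs, finite dimensionality can be dropped.

\begin{thm}\label{vn}
Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, let $A,B\in\mathcal M$ be positive, and let $m>k>0$. If $A$ commutes with $S_{m-1,k}(A,B)$, then $AB=BA$.
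\end{thm}

This makes the matrix theorem stable, uniformly in the size of the matrices. We write $[A,B]=AB-BA$.

\begin{cor}\label{stable}
Given $m>k>0$ and $\varepsilon>0$, there is a $\delta>0$ such that, for every $n$ and all $n\times n$ matrices $0\le A,B\le I$,
\[ \|[A,S_{m-1,k}(A,B)]\|\le\delta\sqrt n\quad\Longrightarrow\quad\|[A,B]\|\le\varepsilon\sqrt n. \]
\end{cor}

We do not know whether Theorem \ref{vn} holds without a trace, and our proof gives no explicit $\delta$.

Two of our tools are borrowed. The Riemann surface of the eigenvalues $\lambda$ of $A+tB$, and the ratio $\Im\lambda/\Im t$ on it, come from Stahl's proof \cite{Stahl,Er}. Truncated powers of a pencil are a standard device in integrable systems, going back to Manakov \cite{Man}, and stationarity on a unitary orbit is also turned into commuting pencils in \cite{MdO}.

Section \ref{prelim} collects elementary facts. In Section \ref{curve} we construct the matrix $K$, and in Section \ref{operators} we prove the inequality that replaces this construction for operators. The results stated above are proved in Section \ref{proofs}.

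\section{Preliminaries}\label{prelim}

We abbreviate $S_{m,k}(A,B)$ to $S_{m,k}$. The derivative of $\Tr[(A+\varepsilon H+tB)^m]$ at $\varepsilon=0$ is $m\Tr[H(A+tB)^{m-1}]$. Taking $H=[K,A]$ and extracting a coefficient gives
\begin{equation}\label{variation}
\frac{d}{d\varepsilon}\Tr[S_{m,k}(e^{\varepsilon K}Ae^{-\varepsilon K},B)]\Big|_{\varepsilon=0}=m\Tr\big[K[A,S_{m-1,k}]\big].
\end{equation}

For a real polynomial $g(a,b)$, set
\begin{equation}\label{Qdef}
Q_g(t;a,b)=\int_0^b g(a+tb-t\beta,\beta)\,d\beta .
\end{equation}
Consider a monomial $g=a^{r-1}b^{s-1}$, and put $N=r+s-1$ and $\kappa=(r-1)!(s-1)!/N!$. The binomial theorem and the beta integral give
\[ Q_g(t;a,b)=\kappa\sum_{j=s}^N\binom Nj a^{N-j}b^jt^{j-s}. \]
For this monomial we define
\begin{equation}\label{Psidef}
\Psi_g(t)=\kappa\sum_{j=s}^NS_{N,j}\,t^{j-s},\qquad P_g(t,\lambda)=\kappa t^{-s}\lambda^N,\qquad C_g=\kappa[A,S_{N,s}],
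\end{equation}
and we extend these definitions linearly to all real polynomials $g$. When $A$ and $B$ are Hermitian, $\Psi_g$ has Hermitian coefficients and $C_g$ is skew-Hermitian.

\begin{lem}\label{lax}
For matrices or bounded operators $A$ and $B$, we have
\[ [A+tB,\Psi_g(t)]=C_g. \]
Moreover, both $P_g(t,A+tB)-\Psi_g(t)$ and $P_g(t,a+tb)-Q_g(t;a,b)$ are polynomials in $1/t$ without constant term.
\end{lem}

\begin{proof}
We may assume that $g$ is a monomial. Since $A+tB$ commutes with its $N$th power, we have
\begin{equation}\label{telescope}
[A,S_{N,j}]+[B,S_{N,j-1}]=0\quad\text{for all }j.
\end{equation}
Hence the commutator telescopes to $C_g$. The two differences consist of the terms with $j<s$ that were omitted from the sums.
\end{proof}

The next fact is due to Motzkin and Taussky \cite{MT}.

\begin{lem}\label{propL}
If $A$ and $B$ are Hermitian and $\det(\lambda I-A-tB)$ is a product of linear factors, then $AB=BA$.
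\end{lem}

\begin{proof}
The factors have the form $\lambda-a_j-tb_j$ with $a_j,b_j$ real. Comparing coefficients in $\Tr[(A+tB)^2]=\sum(a_j+tb_j)^2$ shows that $\|A+iB\|^2=\sum|a_j+ib_j|^2$. By Schur triangularization, $A+iB$ is normal.
\end{proof}

For a real polynomial $g$, let $g^\sharp=2g+ag_a+bg_b$, where subscripts denote partial derivatives. Then
\[ d\big(g\,(a\,db-b\,da)\big)=g^\sharp\,da\wedge db. \]
The map $g\mapsto g^\sharp$ multiplies monomials of degree $j$ by $j+2$, so it is injective. When $g=1$, the following lemma is Wirtinger's inequality. Its proof uses the Pr\"ufer angle of Sturm theory.

\begin{lem}\label{wirtinger}
Let $\Omega\subset\mathbb R^2$ be a compact convex set containing $0$, and suppose that $g^\sharp\ge0$ on $\Omega$. Let $\gamma=(a,b):[\theta_1,\theta_2]\to\Omega$ be smooth, with $0<\theta_2-\theta_1\le\pi$. Assume that $a'\cos\theta+b'\sin\theta=0$ throughout and that $a\cos\theta+b\sin\theta=0$ at both endpoints. Then
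\[ \int_\gamma g\,(a\,db-b\,da)\le0. \]
\end{lem}

\begin{proof}
Identify $\mathbb R^2$ with $\mathbb C$. Form a closed curve $\tilde\gamma$ by adding the segments from $0$ to $\gamma(\theta_1)$ and from $\gamma(\theta_2)$ to $0$. The form vanishes on these segments. By Green's formula, the integral equals $\iint\operatorname{ind}(q)g^\sharp(q)\,dq$, where $\operatorname{ind}(q)$ is the winding number of $\tilde\gamma$ about $q$. This number is zero outside $\Omega$, so it suffices to prove that it is nonpositive almost everywhere.

Let $\theta$ have the constant values $\theta_1$ and $\theta_2$ on the two segments. For $q$ off the curve, put $\zeta=e^{-i\theta}(\tilde\gamma-q)$. On each segment $\Re\zeta$ is constant, and for almost every $q$ it is nonzero there. Along $\gamma$ we have $(\Re\zeta)'=\Im\zeta$, so $(\arg\zeta)'=-1$ whenever $\Re\zeta=0$. A continuous branch of $\arg\zeta$ can therefore cross the levels $\pi/2+\pi\mathbb Z$ only downward, and its net change is less than $\pi$. That change equals $2\pi\operatorname{ind}(q)-(\theta_2-\theta_1)$. Hence $\operatorname{ind}(q)<1$.
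\end{proof}

\section{Derivation of a Common Ascent Direction}\label{curve}

In this section $A$ and $B$ are noncommuting Hermitian matrices. Let $\Omega$ be the convex hull of the origin and the points $(\xi^*A\xi,\xi^*B\xi)$, where $\xi$ runs over the unit vectors.

By Lemma \ref{propL}, the polynomial $\det(\lambda I-A-tB)$ has a factor $F(t,\lambda)$ of degree $d\ge2$ that is irreducible over $\mathbb C$. We may take $F$ to be monic of degree $d$ in $\lambda$. Its roots are real for real $t$, so its coefficients are real. Let $X$ be the compact Riemann surface of $F=0$. Then $t$ and $\lambda$ are meromorphic on $X$, and $t$ has degree $d$.

By Rellich's theorem \cite[Chapter II]{Kato}, near each real $t$ the eigenvalues of $A+tB$ are holomorphic functions of $t$ that are real on the real axis. Thus $t$ is a local coordinate at every point of $X$ over $\mathbb R$. The points over $\infty$ are treated in the same way after the substitution
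\begin{equation}\label{infinity}
(t,\lambda,A,B)\longmapsto(-1/t,\ \lambda/t,\ B,\ -A).
\end{equation}
It follows that
\[ Y=\{\Im t\ge0\}\cup\{t=\infty\}\subset X \]
is a compact surface with smooth boundary $\partial Y=t^{-1}(\mathbb R\cup\{\infty\})$. Each component of $Y$ meets $\partial Y$. The boundary is oriented by increasing $t$, and it consists of circles $\mathbb R/\pi d_j\mathbb Z$, with $\sum d_j=d$, on which $t=\tan\theta$.

In the interior of $Y$, define real functions $a$ and $b$ by
\[ \lambda=a+tb. \]
If $\xi$ is a unit eigenvector of $A+tB$ for $\lambda$, then $a=\xi^*A\xi$ and $b=\xi^*B\xi$. The function $b=\Im\lambda/\Im t$ extends smoothly to the points over $\mathbb R$, where $b=d\lambda/dt$, and so does $a=\lambda-tb$. The substitution \eqref{infinity} replaces $(a,b)$ by $(b,-a)$. Hence $(a,b):Y\to\Omega$ is smooth, and
\begin{equation}\label{tangent}
a'\cos\theta+b'\sin\theta=0\quad\text{on }\partial Y.
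\end{equation}
Since $t$ and $\lambda$ are holomorphic, in the interior we also have
\begin{equation}\label{dbar}
\bar\partial a=-t\,\bar\partial b,\qquad \partial a=-\bar t\,\partial b,\qquad \bar\partial\,Q_g(t;a,b)=g(a,b)\,\bar\partial b.
\end{equation}
For the last identity, write $Q_g=\int_0^bg(\lambda-t\beta,\beta)\,d\beta$.

Let $\alpha_g$ be the smooth real form $g(a,b)(a\,db-b\,da)$ on $Y$. Let $v_g\in C^\infty(Y)$ be the unique solution of the Dirichlet problem
\begin{equation}\label{dirichlet}
d{*}dv_g=-d\alpha_g,\qquad v_g|_{\partial Y}=0.
\end{equation}
Here ${*}dx=dy$ and ${*}dy=-dx$ in any holomorphic coordinate $x+iy$. The function $v_g$ depends linearly on $g$.

\begin{lem}\label{positive}
If $g\ne0$ and $g^\sharp\ge0$ on $\Omega$, then $v_g>0$ in the interior of $Y$, and its inward normal derivative is positive at every point of $\partial Y$.
\end{lem}

\begin{proof}
Away from the branch points, use the coordinate $t=x+iy$. By \eqref{dbar},
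\[ d\alpha_g=g^\sharp(a,b)\,da\wedge db,\qquad da\wedge db=4y\,|\partial b/\partial t|^2\,dx\wedge dy. \]
Thus $v_g$ is superharmonic. If $\partial b$ vanished on an open set, then $a$ and $b$ would be constant there, and $\lambda$ would be a linear function of $t$. This is impossible because $d\ge2$. So $(a,b)$ is a local diffeomorphism on a dense open set. As $g^\sharp$ is a nonzero polynomial, $v_g$ is not harmonic on any open set. The strong minimum principle and Hopf's boundary lemma now give the two claims.
\end{proof}

The function $\ell=\lambda/(t+i)$ is holomorphic in a neighborhood of $Y$. The next proposition ties $v_g$ to its zeros.

\begin{prop}\label{primitive}
If $C_g=0$, then there is a smooth function $G$ on $Y$, equal to $\ell$ times a smooth function, such that
\[ \Im G=v_g,\qquad d\Re G=-{*}dv_g-\alpha_g. \]
\end{prop}

\begin{proof}
Outside a finite subset of $X$, the Riesz projection $\Pi$ of $A+tB$ at the eigenvalue $\lambda$ is holomorphic \cite[Chapter II]{Kato}. Put
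\[ \psi=\Tr[\Pi\Psi_g(t)]/\Tr[\Pi]. \]
By Lemma \ref{lax}, $\Psi_g(t)$ commutes with $\Pi$, so $\psi$ is an average of eigenvalues of $\Psi_g(t)$. Hence $\psi$ is real for real $t$ and is bounded where $t$ is bounded. It therefore extends holomorphically to all points with $t\neq\infty$. In the same way, $P_g(t,\lambda)-\psi$ is an average of eigenvalues of $P_g(t,A+tB)-\Psi_g(t)=O(1/t)$. Thus $t(P_g(t,\lambda)-\psi)$ is holomorphic at the points over $\infty$. Also, $t(P_g(t,\lambda)-Q_g(t;a,b))$ is a polynomial in $1/t$, $a$, and $b$. Consequently $(t+i)(\psi-Q_g(t;a,b))$ is smooth on all of $Y$. Its product with $\ell$ is
\[ G=\lambda\big(\psi-Q_g(t;a,b)\big), \]
which is real on $\partial Y$.

By \eqref{dbar}, we have $\bar\partial G=-\lambda g\,\bar\partial b$, while the $(0,1)$ part of $\alpha_g$ is
\[ g\,(a\,\bar\partial b-b\,\bar\partial a)=\lambda g\,\bar\partial b. \]
So $\eta=dG+\alpha_g$ has type $(1,0)$, which means that ${*}\eta=-i\eta$. The imaginary part of this identity is
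\[ {*}d\Im G=-d\Re G-\alpha_g. \]
Applying $d$ shows that $\Im G$ solves \eqref{dirichlet}, and hence $\Im G=v_g$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{general}
There is a skew-Hermitian matrix $K$ such that $\Tr[KC_g]>0$ for every nonzero real polynomial $g$ with $g^\sharp\ge0$ on $\Omega$.
\end{thm}

\begin{proof}
It suffices to find a real linear functional $\Lambda$ on polynomials that is positive on the polynomials in the statement and vanishes whenever $C_g=0$. Indeed, $\Lambda$ then factors through $g\mapsto C_g$, and every real linear functional on the skew-Hermitian matrices has the form $C\mapsto\Tr[KC]$ with $K$ skew-Hermitian. There are three cases, none of which depends on $g$.

\emph{Case 1: $\ell$ has a zero in the interior of $Y$.} Let $\Lambda(g)$ be the value of $v_g$ there. Lemma \ref{positive} gives positivity. If $C_g=0$, then the function $G$ of Proposition \ref{primitive} vanishes at this point, so $\Lambda(g)=0$.

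\emph{Case 2: $\ell$ has a multiple zero on $\partial Y$.} Let $\Lambda(g)$ be the inward normal derivative of $v_g$ there, in a fixed coordinate. Again Lemma \ref{positive} gives positivity. If $C_g=0$, then $dG$ vanishes at this point, so $\Lambda(g)=0$.

\emph{Case 3: the zeros of $\ell$ in $Y$ are simple and lie on $\partial Y$.} We first count them. Choose a real $t_0$ with $F(t_0,0)\ne0$. The function $\lambda/(t-t_0)$ has exactly $d$ poles on $X$, all simple, so it has $d$ zeros counted with multiplicity. None has $\Im t>0$. Since $F(t,0)$ is a real polynomial, none has $\Im t<0$ either. On $\partial Y$ this function has the same zeros and multiplicities as $\ell$. Hence $\ell$ has $d$ distinct zeros on $\partial Y$.

Some boundary circle $\mathbb R/\pi d_j\mathbb Z$ contains at least $d_j$ of them. So there is a positively oriented boundary arc $\Gamma=[\theta_1,\theta_2]$, with $0<\theta_2-\theta_1\le\pi$, at both ends of which
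\[ \ell=\frac{a\cos\theta+b\sin\theta}{\sin\theta+i\cos\theta} \]
vanishes. Define
\[ \Lambda(g)=-\int_\Gamma{*}dv_g-\int_\Gamma\alpha_g. \]
If $C_g=0$, then $\Lambda(g)=\int_\Gamma d\Re G=0$, because $G$ vanishes at both ends of $\Gamma$. Now let $g$ be as in the statement. The term $-\int_\Gamma{*}dv_g$ is the integral of the inward normal derivative of $v_g$, which is positive by Lemma \ref{positive}. The term $-\int_\Gamma\alpha_g$ is nonnegative by \eqref{tangent} and Lemma \ref{wirtinger}. Thus $\Lambda(g)>0$.
\end{proof}

\section{Derivation of a Differential Inequality for Operators}\label{operators}

Let $(\mathcal M,\tau)$ be as in Theorem \ref{vn}. We write $\|\cdot\|_\infty$ for the operator norm and $\|Z\|_2=\tau(Z^*Z)^{1/2}$. All conditional expectations preserve $\tau$. Throughout this section we assume that
\begin{equation}\label{standing}
0\le A,B\le1,\qquad r,s\ge2,\qquad N=r+s-1,\qquad [A,S_{N,s}]=0.
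\end{equation}
We take $g=a^{r-1}b^{s-1}$ and omit the subscript $g$. By Lemma \ref{lax}, the operators $T(t)=A+tB$ and $\Psi(t)$ commute for all $t$.

In place of the Riemann surface, we use the joint spectra
\[ \Sigma_t=\{(\lambda,\psi)\in\mathbb C^2:\ |p(\lambda,\psi)|\le\|p(T(t),\Psi(t))\|_\infty\text{ for all polynomials }p\}. \]
The points of $\Sigma_t$ correspond to the characters of the unital Banach algebra generated by $T(t)$ and $\Psi(t)$. Let $\mathbb H$ be the open upper half-plane.

\begin{lem}\label{maxprinciple}
Let $t\in\mathbb H$ and $(\lambda,\psi)\in\Sigma_t$, and write $\lambda=a+tb$ with $a,b$ real. Then $\Im\psi\ge\Im Q(t;a,b)$.
\end{lem}

\begin{proof}
Choose a $C^2$ function $\varphi$ on $\mathbb R$ that vanishes on $[0,1]$ and satisfies
\[ g_a(a,b)+\varphi''(a)+\varphi''(b)\ge0\quad\text{on }\mathbb R^2. \]
Since $g_a\ge0$ on $[0,1]^2$, we may take $\varphi''=c(\rho+\rho^N)$, where $\rho$ is the distance to $[0,1]$ and $c$ is large. On $\mathbb H\times\mathbb C^2$, with $y=\Im t$ and $\lambda=a+tb$, define
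\[ \Phi(t,\lambda,\psi)=\Im Q(t;a,b)-\Im\psi+y\varphi(b)+y|t|^{-2}\varphi(a). \]

We claim that $\Phi$ is plurisubharmonic. Restrict it to a complex line, and let $\partial,\bar\partial$ denote the Wirtinger derivatives there. The identities \eqref{dbar} still hold, and they give
\[ \partial\bar\partial Q=g\,\partial\bar\partial b+(g_b-\bar tg_a)|\partial b|^2. \]
If $h$ and $hb$ are real harmonic functions, then $\partial\bar\partial(h\varphi(b))=h\varphi''(b)|\partial b|^2$. This applies to $h=y$, since $yb=\Im\lambda$. It also applies to $h=y|t|^{-2}=\Im(-1/t)$ with $a$ in place of $b$, since $ha=\Im(-\lambda/t)$. Altogether,
\[ \partial\bar\partial\Phi=y\big(g_a+\varphi''(b)+\varphi''(a)\big)|\partial b|^2\ge0. \]

Set $M(t)=\max_{\Sigma_t}\Phi(t,\cdot,\cdot)$. For a polynomial $p$, the maximum of $|p(t,\cdot,\cdot)|$ on $\Sigma_t$ is the spectral radius of $p(t,T(t),\Psi(t))$. By Vesentini's theorem \cite{Ve}, this is subharmonic in $t$. Hence, for a closed disc $\Delta\subset\mathbb H$ and $t\in\Delta$, the set $\{t\}\times\Sigma_t$ lies in the polynomial hull of the compact set $\bigcup_{u\in\partial\Delta}\{u\}\times\Sigma_u$. In a convex domain, the polynomial hull of a compact set equals its plurisubharmonic hull (use \cite[Theorem 4.3.4]{Ho} and the fact that convex domains are Runge). Therefore
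\begin{equation}\label{maxM}
M(t)\le\sup_{\partial\Delta}M\qquad(t\in\Delta).
\end{equation}

By the Hahn-Banach theorem, the character belonging to $(\lambda,\psi)\in\Sigma_t$ extends to a state $\omega$ of $\mathcal M$. Then $a=\omega(A)$ and $b=\omega(B)$ lie in $[0,1]$, and
\[ \Phi=\Im\big(Q(t;a,b)-\omega(\Psi(t))\big). \]
For bounded $t$ this is $O(y)$, as it is the imaginary part of a polynomial with uniformly bounded real coefficients. For large $t$ it is $O(1/|t|)$ by Lemma \ref{lax}, because $\omega(P(t,T(t)))=P(t,\lambda)$. Letting the discs $\Delta$ exhaust $\mathbb H$ in \eqref{maxM}, we obtain $M\le0$, which is the assertion.
\end{proof}

To pass to real $t$, we need a form of simultaneous triangularization.

\begin{lem}\label{triangular}
For commuting $Z_1,Z_2\in\mathcal M$, there is a conditional expectation $E$ onto an abelian von Neumann subalgebra such that $E\,p(Z_1,Z_2)=p(EZ_1,EZ_2)$ for all polynomials $p$.
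\end{lem}

\begin{proof}
Schultz \cite[Theorem 7.1]{Sch} gives a probability measure $\nu$ on $\mathbb C^2$ such that the Brown measure of $p(Z_1,Z_2)$ is $p_*\nu$ for every $p$ (see \cite{CDSZ} for general $\mathcal M$). Charlesworth, Dykema, Sukochev, and Zanin \cite[Theorem 1.2]{CDSZ} give an abelian von Neumann subalgebra whose conditional expectation $E$ preserves the Brown measure of every $p(Z_1,Z_2)$. Thus the normal operator $E\,p(Z_1,Z_2)$ has distribution $p_*\nu$. Apply this to all complex linear combinations of $z_1$, $z_2$, and $p$. By the Cram\'er-Wold theorem, the joint distribution of $EZ_1$, $EZ_2$, and $E\,p(Z_1,Z_2)$ is the image of $\nu$ under $z\mapsto(z_1,z_2,p(z))$. It is therefore carried by the graph of $p$.
\end{proof}

For $t>0$, $\lambda\in\mathbb R$, and $b,\xi\ge0$, define
\begin{align*}
\Theta(t,\lambda,\xi)&=\int_0^\xi\beta^{s-1}(\lambda-t\beta)_+^{r-1}\,d\beta,\\
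L(t,\lambda,b,\xi)&=\Theta_t(t,\lambda,\xi)+b\,\Theta_\lambda(t,\lambda,\xi)=\int_0^\xi(b-\beta)\,w\,d\beta .
\end{align*}
Here $w=(r-1)\beta^{s-1}(\lambda-t\beta)^{r-2}$ if $\lambda>t\beta$, and $w=0$ otherwise. The function $\Theta$ is $C^1$. The continuous function
\begin{equation}\label{gap}
J(t,\lambda,b,\xi)=L(t,\lambda,b,b)-L(t,\lambda,b,\xi)=\int_\xi^b(b-\beta)\,w\,d\beta
\end{equation}
is nonnegative, and for $b,\xi\in[0,\lambda/t]$ it vanishes only when $b=\xi$. For $a,b\ge0$, formula \eqref{Qdef} gives
\[ Q(t;a,b)=\Theta(t,a+tb,b),\qquad \frac{\partial Q}{\partial t}(t;a,b)=L(t,a+tb,b,b). \]

For $t>0$, let $\mathcal A_t$ be the abelian von Neumann algebra generated by $1$, $T(t)$, and $\Psi(t)$, and let $E_t$ be the conditional expectation onto it.

\begin{prop}\label{diffineq}
For all $t>0$, we have $E_t\Psi'(t)\ge L(t,T(t),E_tB,E_tB)$.
\end{prop}

\begin{proof}
Fix $t$, and write $T=T(t)$ and $\Xi=E_tB$. For small $y>0$, let $E=E^y$ be given by Lemma \ref{triangular} for $T(t+iy)$ and $\Psi(t+iy)$. For each character $\omega$ of the range of $E$, the state $\omega\circ E$ gives a point of $\Sigma_{t+iy}$ with $a=\omega(EA)$ and $b=\omega(EB)$. Divide the inequality of Lemma \ref{maxprinciple} by $y$, and then use $J\ge0$. With errors in the operator norm, we get
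\begin{equation}\label{approx}
E\Psi'(t)\ge L(t,ET,EB,EB)-O(y)\ge L(t,ET,EB,E\Xi)-O(y).
\end{equation}

Let $Z$ be $T(t+iy)$ or $\Psi(t+iy)$, and put $Z_0=Z-EZ$. By Lemma \ref{triangular}, $\tau(Z_0^2)=\tau(Z^2)-\tau((EZ)^2)=0$. Therefore
\[ \|\Re Z_0\|_2=\|\Im Z_0\|_2\le\|\Im Z\|_2=O(y). \]
So $\|V-E^yV\|_2\to0$ as $y\to0$ for $V=T(t)$ and $V=\Psi(t)$. The operators $V$ with this property form a unital $*$-algebra that is $\|\cdot\|_2$-closed in $\mathcal M$. Hence all $V\in\mathcal A_t$ have it.

Take $V\ge0$ in $\mathcal A_t$, multiply \eqref{approx} by $EV$, and apply $\tau$. This gives
\[ \tau\big((EV)\Psi'(t)\big)\ge\tau\big((EV)\Theta_t(t,ET,E\Xi)\big)+\tau\big((EV)\Theta_\lambda(t,ET,E\Xi)B\big)-O(y). \]
By polynomial approximation, continuous functions of uniformly bounded commuting self-adjoint pairs respect $\|\cdot\|_2$-limits. Letting $y\to0$, we find that
\[ \tau(V\Psi'(t))\ge\tau\big(V\Theta_t(t,T,\Xi)\big)+\tau\big(V\Theta_\lambda(t,T,\Xi)B\big)=\tau\big(VL(t,T,\Xi,\Xi)\big). \]
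Since $V$ was arbitrary, the proposition follows.
\end{proof}

\section{Proofs of the Main Theorems}\label{proofs}

We put $r=m-k$ and $s=k$, and begin with the results on matrices.

\begin{proof}[Proof of Theorems \ref{ascent} and \ref{main}]
Suppose that $AB\ne BA$, and take $K$ from Theorem \ref{general}. If $(A,B)$ is $(m,k)$-admissible, then $g=a^{r-1}b^{s-1}$ is nonnegative on $\Omega$, and so is $g^\sharp=mg$. By \eqref{Psidef}, $C_g$ is a positive multiple of $[A,S_{m-1,k}]$. Thus $\Tr\big[K[A,S_{m-1,k}]\big]>0$. By \eqref{variation}, this proves Theorem \ref{ascent}. In particular $[A,S_{m-1,k}]\ne0$, which proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
Let $(A,B)$ be an admissible solution of norm $1$. The first equation in \eqref{EL} shows that $AS_{m-1,k}$ is Hermitian, so its two Hermitian factors commute. By Theorem \ref{main}, we may assume that $A=\operatorname{diag}(a_i)$ and $B=\operatorname{diag}(b_i)$. For diagonal matrices, \eqref{EL} is equivalent to
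\begin{equation}\label{diagonal}
a_i^rb_i^s=ca_i^2=cb_i^2\quad\text{for all }i,\qquad\text{where }c=\sum_ja_j^rb_j^s.
\end{equation}
If $c=0$, then $AB=0$. Otherwise $|a_i|=|b_i|$ for all $i$. By admissibility, $a_i^rb_i^s$ has the sign of $a_ib_i$. Hence $B=\operatorname{sgn}(c)A$, and $|a_i|^{m-2}=|c|$ whenever $a_i\neq0$. This is alternative (2). Conversely, an admissible pair of norm $1$ satisfying (1) or (2) commutes and satisfies \eqref{diagonal}.

If $r$ and $s$ are odd, then all Hermitian pairs are admissible. It remains to give a counterexample when one of them is even. By symmetry, we may suppose that $r$ is even. Consider the noncommuting matrices of norm $1$
\[ A=\frac1{\sqrt2}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\0&0\end{pmatrix}. \]
A word with an even number of $A$'s is diagonal, and a word with an odd number has zero diagonal. So the real symmetric matrix $S_{m-1,k}$ is a multiple of $A$, while $S_{m-1,k-1}$ is diagonal. Thus $AS_{m-1,k}=c_1A^2$ and $BS_{m-1,k-1}=c_2B^2$ for some scalars $c_1,c_2$. Taking traces shows that these are the scalars in \eqref{EL}.
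\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We treat minimizers; for maximizers, reverse the inequalities. By \eqref{variation} and Theorem \ref{main}, a local minimizer commutes, so we may assume that it is diagonal. Suppose that $(a_i-a_j)(b_i-b_j)>0$ for some $i,j$. Conjugate $A$ by the rotation through an angle $\theta\in[0,\pi/2]$ in the $(i,j)$ plane, and let $h(\theta)$ be the resulting value of $\Tr[S_{m,k}]$.

For $0<\theta<\pi/2$, the two $2\times2$ blocks are real, admissible, and noncommuting. By Theorem \ref{main}, their commutator $[A,S_{m-1,k}]$ is a nonzero real skew-symmetric matrix, and hence a nonzero multiple of the generator of the rotation. So $h'(\theta)\ne0$ by \eqref{variation}. On the other hand, admissibility gives
\[ h(0)-h(\pi/2)=\binom mk(a_i^r-a_j^r)(b_i^s-b_j^s)>0. \]
Therefore $h$ is strictly decreasing, contrary to local minimality.

Every local minimizer is thus diagonal and oppositely ordered. All such pairs with the given spectra have the same value of $\Tr[S_{m,k}]$. By compactness one of them is a global minimizer, and so all of them are.
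\end{proof}

We turn to operators. Brackets such as $1[B\ge\xi]$ denote spectral projections.

\begin{proof}[Proof of Theorem \ref{vn}]
If $r=1$, the hypothesis is $[A,B^s]=0$. If $s=1$, it is $[B,A^r]=0$, by \eqref{telescope}. In both cases we finish by taking a positive root. After scaling, we may therefore assume \eqref{standing}. We shall construct an element of $\mathcal A_t$ with the same distribution as $B$, and then show that it equals $B$.

For $t>0$ and $\xi\ge0$, put
\[ D_\xi(t)=\Psi(t)-\Theta(t,T(t),\xi)\in\mathcal A_t. \]
Let $\chi_\delta$ be a nondecreasing $C^1$ function equal to $0$ on $(-\infty,0]$ and to $1$ on $[\delta,\infty)$. The chain rule holds under $\tau$ for $C^1$ functions of $t$, $T(t)$, and $\Psi(t)$. For polynomials this follows from commutativity and the trace property, and the general case follows by approximation. Hence Proposition \ref{diffineq} and \eqref{gap} give
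\begin{equation}\label{monotone}
\begin{split}
\frac d{dt}\tau(\chi_\delta(D_\xi))&=\tau\Big(\chi_\delta'(D_\xi)\big(E_t\Psi'-L(t,T,E_tB,\xi)\big)\Big)\\
&\ge\tau\big(\chi_\delta'(D_\xi)J(t,T,E_tB,\xi)\big)\ge0.
\end{split}
\end{equation}

On the range of $1[T(t)\le t\xi]$ we have $\Theta(t,T,\xi)=P(t,T)$, so $D_\xi=O(1/t)$ there by Lemma \ref{lax}. Also $T(t)/t\to B$ in norm. Consequently
\[ \lim_{t\to\infty}\tau(\chi_\delta(D_\xi))\le\limsup_{t\to\infty}\tau(1[T(t)/t\ge\xi])\le\tau(1[B\ge\xi]). \]
Using \eqref{monotone} and letting $\delta\to0$, we obtain
\begin{equation}\label{tail}
\tau(1[D_\xi(t)>0])\le\tau(1[B\ge\xi])\qquad(t>0,\ \xi\ge0).
\end{equation}

With $\xi=2$, this gives $\Psi\le\Theta(t,T,2)\le P(t,T)$. By \eqref{telescope}, our assumptions are preserved by the interchange
\[ (A,B,r,s,t)\longmapsto(B,A,s,r,1/t). \]
By \eqref{Psidef}, it replaces $T$, $P$, and $\Psi$ by $T/t$, $tP$, and $t(P-\Psi)$, where $P=P(t,T)$. It acts on the scalar $Q$ as it does on $\Psi$. The same bound therefore gives $\Psi\ge0$.

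For $\lambda\ge0$, the map $\xi\mapsto\Theta(t,\lambda,\xi)$ is an increasing bijection from $[0,\lambda/t]$ onto $[0,P(t,\lambda)]$. So there are unique positive $A_t,B_t\in\mathcal A_t$ with
\[ A_t+tB_t=T(t),\qquad Q(t;A_t,B_t)=\Psi(t), \]
and the interchange swaps them. Since $1[D_\xi(t)>0]=1[B_t>\xi]$, integrating \eqref{tail} in $\xi$ gives $\tau(B_t)\le\tau(B)$. By symmetry, $\tau(A_t)\le\tau(A)$. Both are equalities, because $A_t+tB_t=A+tB$. Thus \eqref{tail} is an equality for almost every $\xi$, and $B_t$ has the same distribution as $B$.

Now set $h_\delta(t)=\int_0^1\tau(\chi_\delta(D_\xi(t)))\,d\xi$. This function is $C^1$ and nondecreasing, and it tends to $\tau(B_t)=\tau(B)$ as $\delta\to0$. Hence $\int_1^2h_\delta'\,dt\to0$. We may therefore fix a $t\in[1,2]$ and a sequence $\delta\to0$ along which $h_\delta'(t)\to0$. Regard $\mathcal A_t$ as the algebra $L^\infty$ of a probability space. By \eqref{monotone} and Fatou's lemma,
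\begin{equation}\label{fatou}
\liminf_{\delta\to0}\int_0^1\chi_\delta'(D_\xi)\,J(t,T,E_tB,\xi)\,d\xi=0\quad\text{almost everywhere.}
\end{equation}

Consider a point where $B_t>0$. The function $\xi\mapsto D_\xi$ decreases strictly from a positive value at $\xi=0$ to zero at $\xi=B_t\le1$, and it is nonpositive afterward. Since $T\le3$, its slope on $[0,1]$ is at least $-3^{r-1}$. For small $\delta$, the measure $\chi_\delta'(D_\xi)\,d\xi$ thus has mass at least $3^{1-r}$, and its support shrinks to the point $B_t$. So \eqref{fatou} forces $J(t,T,E_tB,B_t)=0$. As $E_tB$ and $B_t$ both lie in $[0,T/t]$, we conclude that $E_tB=B_t$ almost everywhere on $\{B_t>0\}$. It follows that
\[ \tau(BB_t)=\tau\big((E_tB)B_t\big)=\tau(B_t^2)=\tau(B^2), \]
and so $\|B-B_t\|_2=0$. Hence $B$ lies in $\mathcal A_t$ and commutes with $A+tB$. This proves that $AB=BA$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
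If the statement fails for some $\varepsilon$, choose a counterexample for each $\delta=1/j$. In a tracial ultraproduct of the corresponding matrix algebras, these pairs define positive contractions $A$ and $B$ with $[A,S_{m-1,k}]=0$ and $\|[A,B]\|_2\ge\varepsilon$. The ultraproduct is a von Neumann algebra with a faithful normal tracial state, so this contradicts Theorem \ref{vn}.
\end{proof}

\end{document}
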